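\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Def*}{Definition}
\newtheorem{Example}[Thm]{Example}

\theoremstyle{remark}
\newtheorem{Question}[Thm]{Question}
\newtheorem{Remark}[Thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Supertransitivity of Finite Depth Subfactors}
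\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $N\subset M$ be an inclusion of $\mathrm{II}_1$ factors of finite
index $\iota\geq 4$. Its standard invariant contains a sequence of
finite dimensional spaces $P_0,P_1,P_2,\dots$, and $P_n$ always contains
the Temperley--Lieb diagrams on $2n$ points. These are linearly
independent, and their number is the Catalan number
$c_n=\frac{1}{n+1}\binom{2n}{n}$. When there is nothing else in any
$P_n$, the principal graph is an infinite ray. We ask for how long a
subfactor of \emph{finite depth}, meaning one with a finite principal
graph, can imitate this universal case.

\begin{Def*}
The \emph{supertransitivity} of $N\subset M$ is the largest $k$ such
that $\dim P_n=c_n$ for all $n\leq k$.
\end{Def*}

Jones \cite{JonesQT} introduced this notion as an analogue of the degree
of transitivity of a permutation group. It is a well-known open problem
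whether it can take arbitrarily large finite values; see
\cite{JonesQT,BMPS,JMS}. The Haagerup and Asaeda--Haagerup subfactors
\cite{AH} have supertransitivity $3$ and $5$. The largest known value is
$7$, for the extended Haagerup subfactor \cite{BMPS}.

For $\iota\leq 21/4$ the problem is solved by the classification of
standard invariants \cite{JMS,AMP}. Beyond that range, the known bounds
concern one family of graphs at a time. Extending work of Asaeda and
Yasuda \cite{AY}, Calegari, Morrison and Snyder \cite{CMS} proved that a
fixed graph with a long path attached is not a principal graph of index
greater than $4$. Calegari and Guo \cite{CG} allow several attached
paths. These arguments show that the index would fail to be a cyclotomic
integer, so they give no information once a cyclotomic value of the
index is prescribed. As far as we know, no bound was available even for
finite depth subfactors of index $6$.

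We settle the problem for finite depth subfactors of integer index, with
the best possible constant, and for finite depth subfactors of any one
given index.

\begin{Thm}\label{main}
Let $N\subset M$ be a finite depth subfactor of index $\iota\geq4$ and
supertransitivity $k$. In what follows $C$ is an absolute constant.
\begin{enumerate}
\item (Integer Index) If $\iota$ is an integer, then
\[
  k\leq 5.
\]
Equality occurs at index $4$.

\item (General Case) If $\iota$ has degree $D$ over $\Q$, then
\[
  k\leq C\,D\,\iota^{2}\log(D\iota).
\]

\item (Few Branch Points) If $\iota>4$ and the principal graph has $b$
vertices of valence at least three, then
\[
  k\leq C\,b\,\iota^{2}\log(\iota)\log(b\iota).
\]
\end{enumerate}
\end{Thm}

Part (1) follows from Theorem~\ref{thm:integral} and
Example~\ref{ex:ico}. Parts (2) and (3) are Theorems~\ref{thm:general}
and~\ref{thm:branch}. We do not obtain a single bound valid for all
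irrational indices, and we say nothing about infinite depth. Those cases
of the problem remain open.

The method comes from the work of Clair and Whyte \cite{CW} on Betti
numbers of finite covers, which makes L\"uck's approximation theorem
\cite{Luck} quantitative. A polynomial in the Laplacian has the same
normalized trace on a finite cover as on the infinite one, as long as
its degree is small compared with the shortest new loop. Clair and Whyte
use this with Chebyshev polynomials to bound an atom of the finite
spectral measure. Integrality supplies further information on that
measure, through a lower bound for a determinant.

In our setting Temperley--Lieb replaces the infinite cover, and $k$
replaces the length of the shortest loop. The difference is that the
Temperley--Lieb spectral measures violate the arithmetic constraints
which every finite depth subfactor satisfies. The comparison therefore
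yields a bound on $k$ itself.

We make the comparison for two operators. For part (1) it is the square
of the adjacency matrix of the principal graph. A theorem of Ostrik
\cite{Ostrik} implies that its spectral measure at the root satisfies
L\"uck's determinant inequality. For part (2) it is the twist of the
Drinfeld center, whose eigenvalues are roots of unity and whose moments
are given by a formula of Ng and Schauenburg \cite{NS}. Part (3) follows
from part (2) and a height bound of Amoroso and Zannier \cite{AZ}.

\section{Tails}\label{sec:tails}

We first fix notation and look at some examples. General references are
\cite{JonesPA,JMS,Muger,ENO}.

Let $N\subset M$ have finite depth. Write $X$ for the $N$--$M$ bimodule
$L^2(M)$, and put $A=X\otimes\overline{X}$. The summands of the tensor
powers of $A$ generate a unitary fusion category $\cC$, the \emph{even
part}. We give it the spherical structure in which all dimensions $d(V)$
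are positive. Then
\[
  d(A)=\iota,\qquad P_n=\Hom_{\cC}(\one,A^{\otimes n}).
\]
We write $[W:V]=\dim\Hom(V,W)$, and $\dim\cC=\sum d(V)^2$, the sum being
over simple objects.

The even vertices of the principal graph are the simple objects of
$\cC$, and the root is $\one$. If $\Lambda$ is the adjacency matrix
between even and odd vertices, then tensoring with $A$ has matrix
\[
  B=\Lambda\Lambda^{T}.
\]
Thus $\dim P_n$ counts closed walks of length $2n$ at the root. The
supertransitivity is the length of the \emph{tail}, the unbranched path
with which the graph begins.

\begin{Lemma}\label{lem:field}
The field $K=\Q(\iota)$ is an abelian extension of $\Q$, and it contains
$d(V)$ for every object $V$ of $\cC$. Every conjugate of $\iota$ is an
eigenvalue of $B$ and lies in $[0,\iota]$.
\end{Lemma}

\begin{proof}
The matrix $B$ is positive semidefinite and irreducible, with
non-negative integer entries. The dimensions of the simple objects form
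a positive eigenvector with eigenvalue $\iota$. By the Perron--Frobenius
theorem, $\iota$ is the largest eigenvalue and is simple. The
eigenvector is normalized by $d(\one)=1$, so it is the unique solution
of a linear system over $K$. This gives every assertion except that $K$
is abelian. That holds because dimensions in a fusion category are
cyclotomic integers \cite[Corollary 8.54]{ENO}.
\end{proof}

\begin{Example}
A finite group $G$ acting transitively on a set $\Omega$ gives a
subfactor of index $\abs{\Omega}$ for which $A$ is the permutation
representation. Here $\dim P_n$ is the number of orbits on $\Omega^n$.
If $\abs{\Omega}\geq4$, there are at least $15$ orbits on $\Omega^4$,
while $c_4=14$. So $k\leq3$, with equality for triply transitive groups.
\end{Example}

Integer index allows longer tails than permutation groups do.

\begin{Example}\label{ex:ico}
The two dimensional representation of the binary icosahedral group gives
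a subfactor of index $4$ whose principal graph is the affine diagram
$E_8^{(1)}$. Its even part is the representation category of the
alternating group $A_5$. The character of $A$ takes the values
\[
  0,\quad 1,\quad \tfrac{3-\sqrt5}{2},\quad \tfrac{3+\sqrt5}{2},\quad 4
\]
on proportions $\frac14,\frac13,\frac15,\frac15,\frac1{60}$ of the
group. For $n=1,\dots,6$, the dimensions of $P_n$ are
$1,2,5,14,42,133$. Since $c_6=132$, we have $k=5$.
\end{Example}

In this example conjugate character values occur equally often, and the
values $0$ and $1$ account for more than half of the group. The next
section shows that the first feature is forced at every integer index,
and that it always leads to a large mass at $0$ and $1$.

\section{The Integral Case}\label{sec:integral}

The argument for integer index uses only the even part, so we state the
result for fusion categories.

\begin{Thm}\label{thm:integral}
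Let $\cC$ be a spherical fusion category over $\C$ in which every object
has integer dimension. Let $A$ be an object such that the matrix $B$ of
tensoring with $A$ is symmetric and positive semidefinite. Then
\[
  \dim\Hom(\one,A^{\otimes n})\neq c_n \quad\text{for some } n\leq 6.
\]
\end{Thm}

By Lemma~\ref{lem:field}, the even part of a finite depth subfactor of
integer index satisfies these hypotheses.

Let $R$ be the complexified Grothendieck ring of $\cC$, and let
$\tau\colon R\to\C$ take the coefficient of $\one$. We use the following
theorem of Ostrik \cite[Theorem 2.13]{Ostrik} on formal codegrees. To
each irreducible representation $E$ of $R$ there corresponds a simple
object $Y_E$ of the Drinfeld center $\cZ(\cC)$, in such a way that
\begin{equation}\label{eq:ostrik}
  \tau=\sum_E \frac{d(Y_E)}{\dim\cC}\,\Tr_E .
\end{equation}
Here $d(Y_E)$ is the dimension of the underlying object of $\cC$. Under
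our hypotheses, the coefficients in \eqref{eq:ostrik} are rational.

For an eigenvalue $y$ of $B$, define the idempotent
\[
  e_y=\prod_{y'\neq y}\frac{[A]-y'}{y-y'}\in R,
\]
where $y'$ runs over the other distinct eigenvalues. Let $\mu$ give mass
$\tau(e_y)$ to $y$. This is the spectral measure of $B$ at the basis
vector $\one$. It is a probability measure on $[0,\infty)$, and
\[
  \int y^n\,d\mu(y)=\dim\Hom(\one,A^{\otimes n}).
\]

L\"uck's determinant inequality concerns the counting measure on the
eigenvalues of an integer matrix, and it usually fails for the spectral
measure at a single vertex. For $\mu$ it holds.

\begin{Lemma}\label{lem:det}
For every $Q\in\Z[y]$,
\[
  \int_{\{Q\neq0\}}\log\abs{Q(y)}\,d\mu(y)\geq0 .
\]
\end{Lemma}

\begin{proof}
Each $\Tr_E(e_y)$ is the rank of an idempotent, so $\tau(e_y)$ is
rational by \eqref{eq:ostrik}. An automorphism $\sigma$ of
$\overline{\Q}$ permutes the eigenvalues of $B$, and the formula for
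$e_y$ gives
\[
  \tau(e_{\sigma y})=\sigma\bigl(\tau(e_y)\bigr)=\tau(e_y).
\]
Hence $\mu$ is a convex combination of uniform measures on Galois orbits
of algebraic integers. On each orbit, either $Q$ vanishes identically or
the product of its values is a non-zero integer.
\end{proof}

Put $m_0=\mu(\{0\})$ and $m_1=\mu(\{1\})$.

\begin{Lemma}\label{lem:atoms}
If $\int y\,d\mu=1$, then $7m_0+2m_1\geq2$.
\end{Lemma}

\begin{proof}
For $y>0$, $y\neq1$, let
\[
  g(y)=y-\tfrac45\log\abs{y(y-1)} .
\]
This function tends to $+\infty$ at $0$, $1$ and $\infty$. Its critical
points are the roots $(13\pm\sqrt{89})/10$ of $5y^2-13y+4$, where it
takes the values $1.422\ldots$ and $1.534\ldots$. So $g\geq7/5$.
Integrate over the complement of $\{0,1\}$ and apply Lemma~\ref{lem:det}
with $Q=y(y-1)$. The result is
\[
  1-m_1\geq\tfrac75\,(1-m_0-m_1),
\]
which is the stated inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
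Suppose that the moments of $\mu$ are $c_n$ for all $n\leq6$. The
orthonormal polynomials for the Catalan moments are the Chebyshev
polynomials $u_j(y)=U_{2j}(\sqrt{y}/2)$, which begin
\[
  u_0=1,\quad u_1=y-1,\quad u_2=y^2-3y+1,\quad u_3=y^3-5y^2+6y-1 .
\]
Products of two of these have degree at most $6$, so these four are
orthonormal for $\mu$ as well. Set
\[
  p=u_0-2u_1+3u_2-3u_3=9-29y+18y^2-3y^3 .
\]
Then $p(0)=9$ and $p(1)=-5$, and therefore
\[
  81m_0+25m_1\leq\int p^2\,d\mu=1+4+9+9=23 .
\]
But Lemma~\ref{lem:atoms} gives
\[
  81m_0+25m_1\geq\tfrac{81}{7}\,(7m_0+2m_1)\geq\tfrac{162}{7}>23 ,
\]
a contradiction.
\end{proof}

\begin{Remark}
For the representation category of a finite group, Lemma~\ref{lem:det}
is the step behind Burnside's theorem on zeros of characters.
Lemma~\ref{lem:atoms} is then a version of Thompson's observation that
an irreducible character is often zero or a root of unity; see
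\cite[Chapter 3]{Isaacs}. The function $g$ is a simple instance of
Smyth's auxiliary functions \cite{Smyth}, and could be replaced by
Siegel's trace bound \cite{Siegel}.
\end{Remark}

\begin{Remark}
The extended Haagerup subfactor shows that Theorem~\ref{thm:integral} is
false without integrality. For irrational index, the proof of
Lemma~\ref{lem:det} shows only that $\mu$ is invariant under the
automorphisms which fix $\iota$.
\end{Remark}

\section{General Bounds}\label{sec:general}

For an arbitrary index we replace $\mu$ by a measure on the roots of
unity. There, invariance under the automorphisms fixing $\iota$ is still
a strong condition. Throughout this section $N\subset M$ has finite
depth, index $\iota\geq4$, and supertransitivity $k\geq2$.

\subsection{Preliminaries}
Let $F\colon\cZ(\cC)\to\cC$ be the forgetful functor. The center is a
modular category of dimension $(\dim\cC)^2$ \cite{Muger}, and by Vafa's
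theorem the twist $\theta_Y$ of each simple object $Y$ is a root of
unity \cite{Vafa,Etingof}.

\begin{Def}
The \emph{twist measure} of an object $V$ of $\cC$ is the positive
measure on the unit circle
\[
  \eta_V=\frac{1}{\dim\cC}\sum_Y d(Y)\,[F(Y):V]\;\delta_{\theta_Y},
\]
where $Y$ runs over the simple objects of $\cZ(\cC)$.
\end{Def}

We need two facts about it. First, the adjoint of $F$ sends $V$ to an
object lying over $\bigoplus_W W\otimes V\otimes\overline W$, the sum
being over simple $W$ \cite[Proposition 5.4]{ENO}. Taking dimensions
shows that $\eta_V$ has total mass $d(V)$. Second, let $\nu_n(V)$ be the
$n^{th}$ Frobenius--Schur indicator, that is, the trace of the rotation
by one tensor factor on $\Hom(\one,V^{\otimes n})$. Ng and Schauenburg
\cite[Theorem 4.1]{NS} prove that
\begin{equation}\label{eq:NS}
  \int\theta^n\,d\eta_V(\theta)=\nu_n(V)\qquad(n\geq1).
\end{equation}
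In particular $\eta_{\one}$ is a probability measure with first moment
$1$, so
\begin{equation}\label{eq:unit}
  \eta_{\one}=\delta_1 .
\end{equation}

From now on $\eta=\eta_A$, which has total mass $\iota$. Its low moments
are the same as for Temperley--Lieb.

\begin{Lemma}\label{lem:local}
We have $\int\theta\,d\eta=1$, and $\int\theta^n\,d\eta=2$ for
$2\leq\abs{n}\leq k$.
\end{Lemma}

\begin{proof}
For $1\leq n\leq k$, the Temperley--Lieb diagrams form a basis of $P_n$.
The rotation permutes this basis, so $\nu_n(A)$ is the number of
diagrams it fixes. Through their shaded regions, the diagrams correspond
to the non-crossing partitions of $\Z/n$, and the rotation acts by
translation. An invariant partition is the partition into cosets of a
subgroup. It is non-crossing only if the subgroup is trivial or is all
of $\Z/n$. This gives one fixed diagram for $n=1$ and two for $n\geq2$.
Now use \eqref{eq:NS}, and take complex conjugates for negative $n$.
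\end{proof}

These moments suggest an atom of mass about $2$ near $\theta=1$. We need
to know that it sits exactly at $1$.

\begin{Lemma}\label{lem:atom1}
$\eta(\{1\})\geq 2-1/\dim\cC$.
\end{Lemma}

\begin{proof}
Let $\cD$ be the multifusion category of $N$--$N$, $N$--$M$, $M$--$N$
and $M$--$M$ bimodules generated by $X$ and $\overline X$. Its diagonal
components are $\cC_+=\cC$ and the dual even part $\cC_-$. An object of
$\cZ(\cD)$ has the form $Y=Y_+\oplus Y_-$ with $Y_\pm$ in $\cC_\pm$, and
the functors $Y\mapsto Y_\pm$ are braided equivalences
$\cZ(\cD)\to\cZ(\cC_\pm)$ \cite[Theorem 2.5.1]{KZ}. A spherical
structure with positive dimensions is unique, so the resulting
equivalence between $\cZ(\cC_+)$ and $\cZ(\cC_-)$ preserves dimensions
and twists. In particular $\dim\cC_-=\dim\cC$.

Let $Y$ be a simple object of $\cZ(\cD)$ other than the unit, with half
braiding $\gamma$. We claim that the linear map
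\begin{align*}
  \Hom(\one,Y_+)\oplus\Hom(\one,Y_-)&\longrightarrow
     \Hom(X,X\otimes Y_-),\\
  (v_+,v_-)&\longmapsto
     \gamma_X\circ(v_+\otimes\id_X)-\id_X\otimes v_-
\end{align*}
is injective. Suppose $v=v_+\oplus v_-$ is in the kernel, and consider
the objects $W$ for which
\[
  \gamma_W\circ(v\otimes\id_W)=\id_W\otimes v .
\]
They include $X$. They are closed under tensor products and summands,
because $\gamma$ is multiplicative and natural. They are also closed
under duals: apply naturality of $\gamma$ to the coevaluation
$\one\to W\otimes\overline W$, and use Frobenius reciprocity. So the
identity holds for every $W$ in $\cD$. This says that $v$ is a morphism
from the unit to $Y$ in $\cZ(\cD)$, and hence $v=0$.

Since $X\otimes Y_-\cong Y_+\otimes X$, the target of our map has
dimension $[Y_+:A]$. Therefore
\[
  [Y_+:A]\geq[Y_+:\one]+[Y_-:\one].
\]
When $Y$ is the unit, the left side is $1$ and the right side is $2$.
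Multiply by $d(Y_+)/\dim\cC$ and sum over all simple $Y$ with
$\theta_Y=1$. By \eqref{eq:unit}, applied to $\cC_+$ and to $\cC_-$,
each of the two terms on the right sums to $1$. The unit accounts for
the loss of $1/\dim\cC$.
\end{proof}

\subsection{Galois symmetry and supertransitivity}
Let $f$ be the conductor of the abelian field $K=\Q(\iota)$. Thus
$K\subset\Q(\zeta_f)$, and the primes dividing $f$ are those which
ramify in $K$. Let $H<(\Z/f)^\times$ be the subgroup fixing $K$. Its
index is $D=[K:\Q]$. Let $L$ be the least common multiple of $f$ and the
orders of the twists.

\begin{Def}
An integer $a$ is \emph{admissible} if it is prime to $L$ and its
residue modulo $f$ lies in $H$.
\end{Def}

The next lemma is a case of the Galois symmetry of indicators, which is
familiar from \cite{KSZ,NS2}.

\begin{Lemma}\label{lem:galois}
If $a$ is admissible, then $\int\theta^a\,d\eta=1$.
\end{Lemma}

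\begin{proof}
The automorphism $\zeta_L\mapsto\zeta_L^a$ of $\Q(\zeta_L)$ fixes $K$.
By Lemma~\ref{lem:field} it fixes all the masses of $\eta$. Apply it to
the identity $\int\theta\,d\eta=1$.
\end{proof}

Comparing with Lemma~\ref{lem:local}, we see that no integer between $2$
and $k$ is admissible.

\begin{Example}
The Haagerup subfactor has $K=\Q(\sqrt{13})$ and $L=39$ \cite{Izumi}.
The integer $4$ is admissible, so $k\leq3$. This is the true value.
\end{Example}

In general this observation is not enough, because we have no control
over $L$. It may be divisible by every prime up to $k$. What we can use
is a cluster of admissible integers, wherever on the line it happens to
be.

\begin{Prop}\label{prop:cluster}
Let $S$ be a set of odd admissible integers, any two of which differ by
at most $k$. Then
\[
  \abs{S}\leq\iota^2-3\iota+3 .
\]
\end{Prop}

\begin{proof}
Since $k\geq2$, the object $A$ is the sum of $\one$ and a simple object
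of dimension $\iota-1$. So $\dim\cC\geq1+(\iota-1)^2$. Put
\[
  \ep=\frac{1}{\iota^2-2\iota+2},\qquad \eta'=\eta-(2-\ep)\,\delta_1 .
\]
By Lemma~\ref{lem:atom1}, $\eta'$ is a positive measure. Its total mass
is $\iota-2+\ep$.

Let $s=\abs{S}\geq1$ and $p(\theta)=\sum_{a\in S}\theta^a$.
Lemma~\ref{lem:galois} gives
\[
  \int p\,d\eta'=s-(2-\ep)s=-(1-\ep)s .
\]
Although $p$ may have enormous degree, $\abs{p}^2$ is a trigonometric
polynomial of degree at most $k$. All its frequencies are even, so
Lemma~\ref{lem:local} gives
\[
  \int\abs{p}^2\,d\eta'=s\iota+2s(s-1)-(2-\ep)s^2=s(\iota-2)+\ep s^2 .
\]
The Cauchy--Schwarz inequality for $\eta'$ now reads
\[
  (1-\ep)^2s^2\leq(\iota-2+\ep)\bigl(s(\iota-2)+\ep s^2\bigr),
\]
which simplifies to
\[
  s\,(1-\ep\iota)\leq(\iota-2)(\iota-2+\ep).
\]
To finish, substitute
\[
  1-\ep\iota=\ep(\iota-1)(\iota-2),\qquad
  \iota-2+\ep=\ep(\iota-1)(\iota^2-3\iota+3). \qedhere
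\]
\end{proof}

\subsection{Choosing the exponents}
It remains to find a large set $S$. We use the usual construction of
admissible tuples from sieve theory: a set of $s$ integers can be
translated away from the multiples of any prime larger than $s$. So the
large prime factors of $L$ cost nothing unless they divide $f$.

Let $\cP$ be the set of primes which are at most $\iota^2$ or which
ramify in $K$.

\begin{Thm}\label{thm:general}
A finite depth subfactor whose index $\iota\geq4$ has degree $D$ over
$\Q$ has supertransitivity
\begin{equation}\label{eq:explicit}
  k<D\,\iota^2\prod_{\ell\in\cP}\Bigl(1-\frac1\ell\Bigr)^{-1}.
\end{equation}
In particular, $k\leq C\,D\,\iota^2\log(D\iota)$ for an absolute
constant $C$.
\end{Thm}

\begin{proof}
Suppose \eqref{eq:explicit} fails, so that in particular $k\geq2$. Put
$s=\lfloor\iota^2\rfloor$ and $m=f\prod_{\ell\in\cP}\ell$. Call an
integer \emph{good} if it is prime to $m$ and its residue modulo $f$
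lies in $H$. The map $(\Z/m)^\times\to(\Z/f)^\times$ is onto, so the
good integers fill $\varphi(m)/D$ residue classes modulo $m$. On
average, a block of $k$ consecutive integers therefore contains
\[
  \frac{k\,\varphi(m)}{Dm}
  =\frac kD\prod_{\ell\in\cP}\Bigl(1-\frac1\ell\Bigr)\geq s
\]
good integers. Choose distinct good $a_1,\dots,a_s$ in one such block.

If $\ell$ is a prime factor of $L$ outside $\cP$, then $\ell>s$, and so
the $a_i$ miss some residue class modulo $\ell$. By the Chinese
remainder theorem there is a multiple $t$ of $m$ such that no $a_i+t$ is
divisible by any of these primes. The integers $a_i+t$ are still good,
so they are admissible. They are odd because $2\in\cP$.
Proposition~\ref{prop:cluster} gives
\[
  \lfloor\iota^2\rfloor\leq\iota^2-3\iota+3,
\]
which is false. This proves \eqref{eq:explicit}.

A prime which ramifies in $K$ divides the discriminant of the minimal
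polynomial of $\iota$. By Lemma~\ref{lem:field} that discriminant is at
most $\iota^{D^2}$. Hence
\[
  \abs{\cP}\leq\iota^2+D^2\log_2\iota .
\]
The product in \eqref{eq:explicit} is at most the same product over the
first $\abs{\cP}$ primes, and this is $O(\log\abs{\cP})$ by Mertens'
theorem.
\end{proof}

\begin{Remark}\label{rem:An}
The proof needs only that $\iota>2$ and that the Temperley--Lieb
diagrams form a basis of $P_n$ for $n\leq k$. So it also applies, with
$k=r-1$, to the subfactor with principal graph $A_r$, $r\geq4$. This has
index $4\cos^2\frac{\pi}{r+1}<4$, of degree $\varphi(r+1)/2$. For these
subfactors the bound is sharp up to the logarithm. Removing $D$ from the
bound would require an argument which distinguishes $\iota>4$ from
$\iota<4$.
\end{Remark}

\section{Few Branch Points}\label{sec:branch}

The degree of the index can be bounded from the shape of the principal
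graph. The idea of playing cyclotomicity against the number of
eigenvalues larger than $2$ is taken from \cite{CMS,CG}. We combine it
with a special case of the theorem of Amoroso and Zannier \cite{AZ}:
there is an absolute constant $c>0$ such that the logarithmic Weil
height satisfies
\begin{equation}\label{eq:AZ}
  h(z)\geq c
\end{equation}
whenever $z\neq0$ is not a root of unity and has degree at most $2$ over
an abelian extension of $\Q$.

A \emph{branch point} of the principal graph is a vertex of valence at
least three, with multiple edges counted according to their
multiplicity.

\begin{Lemma}\label{lem:degree}
If a finite depth subfactor has index $\iota>4$ of degree $D$, and its
principal graph has $b$ branch points, then
\[
  D\leq\frac{b\log\iota}{2c}.
\]
\end{Lemma}

\begin{proof}
Deleting the branch points leaves a graph of norm at most $2$. By
interlacing, the principal graph has at most $b$ eigenvalues larger than
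$2$, and so $B$ has at most $b$ eigenvalues larger than $4$. By
Lemma~\ref{lem:field}, at most $b$ of the conjugates
$\iota_1,\dots,\iota_D$ of $\iota$ lie in $(4,\iota]$, and the others
lie in $[0,4]$.

Write $\iota=z+2+z^{-1}$ with $z>1$, and consider
\[
  G(t)=\prod_{j=1}^{D}\bigl(t^2-(\iota_j-2)t+1\bigr)\in\Z[t].
\]
Every root of $G$ is conjugate to $z$ or to $z^{-1}$, so the logarithmic
Mahler measure of $G$ is $2D\,h(z)$. The number $z$ has degree at most
$2$ over the abelian field $K$, so this is at least $2Dc$ by
\eqref{eq:AZ}. On the other hand, a factor with $\iota_j\leq4$ has both
roots on the unit circle, and each remaining factor contributes at most
$\log\iota$. Thus $2Dc\leq b\log\iota$.
\end{proof}

Inserting this in Theorem~\ref{thm:general} gives:

\begin{Thm}\label{thm:branch}
There is an absolute constant $C$ such that a finite depth subfactor of
index $\iota>4$, whose principal graph has $b$ branch points, has
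supertransitivity
\[
  k\leq C\,b\,\iota^2\log(\iota)\log(b\iota).
\]
\end{Thm}

\section{Applications And Questions}

Classification arguments proceed under an upper bound on the index. In
that situation Theorems~\ref{thm:general} and~\ref{thm:branch} say that
a long tail forces the rest of the graph to be complicated.

\begin{Cor}
For every $I>4$ there is a $c_I>0$ with the following property. If a
finite depth subfactor has index in $(4,I]$ and supertransitivity
$k\geq2$, then both the degree of its index and the number of branch
points of its principal graph are at least $c_I\,k/\log k$.
\end{Cor}

The families treated in \cite{CMS,CG} are obtained by lengthening the
pendant edges of a fixed graph. We can lengthen the interior edges too.

\begin{Cor}
Fix a finite graph $\Gamma$. The subfactors of index greater than $4$
whose principal graph is a subdivision of $\Gamma$ have bounded
supertransitivity.
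\end{Cor}

\begin{proof}
Subdivision does not change the branch points or their valences, and the
index is at most the square of the largest valence. Apply
Theorem~\ref{thm:branch}.
\end{proof}

Theorem~\ref{thm:integral} also has consequences which do not mention
subfactors.

\begin{Example}
Let $V$ be a finite dimensional module over a semisimple complex Hopf
algebra. Taking $A=V\otimes V^*$, we find that the spaces of invariants
in $(V\otimes V^*)^{\otimes n}$ cannot have dimension $c_n$ for all
$n\leq6$, whatever the dimension of $V$.
\end{Example}

\begin{Example}
Let $u$ be the fundamental representation of a quantum permutation group
on $r\geq4$ points. For the full quantum permutation group $S_r^+$, the
invariants in $u^{\otimes n}$ have a basis indexed by the $c_n$
non-crossing partitions \cite{Banica}. Now take a finite quantum
subgroup of $S_r^+$. The character of $u$ is a sum of projections, so
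the matrix of tensoring with $u$ is positive semidefinite. By
Theorem~\ref{thm:integral}, the subgroup has an additional invariant in
$u^{\otimes n}$ for some $n\leq6$. This is a quantum counterpart of the
fact that only the symmetric and alternating groups are $6$-transitive,
and it requires no classification.
\end{Example}

For integer index above $4$, the longest tails we know have length $3$,
as for triply transitive groups.

\begin{Question}
Is there a finite depth subfactor of integer index greater than $4$ with
supertransitivity $4$ or $5$?
\end{Question}

The bound of Theorem~\ref{thm:general} involves both the size and the
degree of the index. For $D=1$, Theorem~\ref{thm:integral} removes the
dependence on the size.

\begin{Question}
Is the supertransitivity of a finite depth subfactor bounded in terms of
$D$ alone? Is this true for quadratic indices?
\end{Question}

By Remark~\ref{rem:An}, removing the dependence on the degree needs a
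further idea.

\begin{Question}
Can a sequence of finite depth subfactors with indices in a fixed
interval $(4,I]$ have supertransitivity tending to infinity?
\end{Question}

\end{document}
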